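# Sheeting without area bounds, and a half-space theorem for stable minimal hypersurfaces in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sheeting theorem for weakly stable constant mean curvature (CMC) hypersurfaces holds in every dimension with no area bound. Transverse self-intersections are allowed, a height bound on one side suffices, and smooth immersions need not be proper. It follows that, for every $n$, a complete connected two-sided stable minimal hypersurface immersed in a half-space of $\mathbb R^{n+1}$ is a hyperplane.

## 1. Introduction

Let $n\ge2$. Throughout, $x=(x',h):M^n\to\mathbb R^n\times\mathbb R$ is a smooth immersion of a manifold without boundary. It has a global unit normal $\nu$, second fundamental form $A$, and constant mean curvature $H=\operatorname{tr}A$. Integrals are taken with respect to the induced measure $\mu$. We write $B_r$ for balls in $\mathbb R^{n+1}$, $D_r$ for balls in $\mathbb R^n$, and $\mathcal B_r(q)$ for intrinsic balls in $M$.

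The immersion is *weakly stable* if
$$\int|A|^2\varphi^2\le\int|\nabla\varphi|^2\qquad\text{for all }\varphi\in C_c^\infty(M)\text{ with }\int\varphi=0 .$$
It is *stable* if the inequality holds for all $\varphi\in C_c^\infty(M)$.

### Known results

Schoen and Simon [SS] proved the sheeting theorem for stable embedded hypersurfaces of bounded area. Bellettini, Chodosh and Wickramasekera [BCW, Theorem 2] extended it to weakly stable CMC hypersurfaces in $B_R$. They assume area at most $\Lambda R^n$, $|H|\le H_0/R$, a singular set of codimension at least seven, and no transverse self-intersections. If such a hypersurface lies in the slab $\{|x_{n+1}|\le\delta_0R\}$, where $\delta_0=\delta_0(n,H_0,\Lambda)$, then it is a union of smooth graphs in $B_{R/2}$.

The strongest later results I know are the following.

* Bellettini [Be] proved sheeting for stable minimal immersions whose singular set has locally finite $\mathcal H^{n-2}$ measure. He assumes that the total tilt excess is small, which follows from a slab condition whose width depends on the area bound. Minter–Xiao [MX] and Wang–Zhang [WZ] developed the corresponding regularity and compactness theories under area bounds.
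* For $n\le6$, smooth stable minimal immersions satisfy curvature estimates with no area bound. This follows from the stable Bernstein theorem [dCP, FCS, Po, CL, CLMS, Ma], recently completed by Hong–Li–Wang [HLW]. That theorem is false for $n\ge7$ [HS].
* In all dimensions, Colding and Minicozzi [CM] proved that a complete, *properly* immersed, two-sided stable minimal hypersurface is flat if $|x_{n+1}|\le|x'|^a$ outside a compact set, for some $a<1$. They first deduce Euclidean volume growth from the height bound. They also point out that, for stationary varifolds, this deduction fails under linear height growth of arbitrarily small slope.

### New results

We consider two settings.

**(I)** $\mathcal B_R(p)$ has compact closure in $M$. In this case we put $S=\emptyset$.

**(II)** $x$ is a proper map into $B_R\setminus S$, where $S$ is relatively closed in $B_R$ and $\mathcal H^{n-4}(S)=0$. For $n\le4$ this means $S=\emptyset$. Moreover $\mu(x^{-1}(K))<\infty$ for each compact $K\subset B_R$.

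The finiteness in (II) is only qualitative, and it is automatic when $S=\emptyset$.

**Theorem A (one-sided sheeting).** *There are $\delta_0>0$ and $C$, depending only on $n$, with the following property. Let $x$ be weakly stable with $x(p)=0$, and assume (I) or (II). Suppose that $0<\delta\le\delta_0$, that $|H|\le\delta/R$, and that*
$$h\ge-\delta R$$
*on $\mathcal B_R(p)$ in case (I), or on $M$ in case (II). Then $x$ maps the component of $\{|x'|<R/2\}\subset M$ containing $p$ diffeomorphically onto $\operatorname{graph}(u)\setminus S$, where $u\in C^\infty(D_{R/2})$ and*
$$R^{-1}|u|+|Du|+R|D^2u|\le C\delta. \tag{1.1}$$

**Corollary B (sheeting in a slab).** *There is $\delta_1=\delta_1(n)>0$ with the following property. Let $x$ be weakly stable and satisfy (II). Suppose that $|h|\le\delta R$ on $M$, where*
$$0<\delta\,(1+|H|R)\le\delta_1 .$$
*Then $\overline{x(M)}\cap(D_{R/2}\times\mathbb R)$ is a finite union of smooth CMC graphs over $D_{R/2}$, each satisfying (1.1) with $C=C(n)$. If there are no transverse self-intersections, the graphs can be ordered.*

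This contains [BCW, Theorem 2]. It removes the area bound and the restriction on self-intersections, and it allows a larger singular set. The dependence on $H$ is optimal up to the value of $\delta_1$, as spheres of radius $\delta R$ show.

**Corollary C (half-space theorem).** *Let $x$ be a complete, connected, weakly stable minimal immersion. If*
$$\liminf_{R\to\infty}\ \frac1R\sup_{\mathcal B_R(p)}(-h)<\delta_0(n),$$
*then $x(M)$ is a hyperplane. This applies in particular if $x(M)$ lies in a half-space, or in a region $\{x_{n+1}\ge-\delta|x|-K\}$ with $0\le\delta<\delta_0$.*

Compared with the Bernstein theorem of [CM], properness is not assumed, the height is bounded on one side only, and small linear growth is allowed. In particular, no complete two-sided stable minimal hypersurface is bounded, in any dimension. Without stability there are complete non-flat minimal surfaces in a slab [JX] and in a ball [Na].

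To my knowledge, all three results are new for every $n\ge7$, even for smooth stable minimal immersions. In these dimensions there is no a priori area bound in setting (II). Indeed, the $k$-fold covers of the minimal cone over $S^1\times S^{n-2}$ are connected, and they are stable by Hardy's inequality, because $|A|^2=(n-1)|x|^{-2}$ and $n-1\le(n-2)^2/4$. Unlike [Be, CM, WZ], we do not allow branch points.

### Method

We start from a very small graphical piece near an almost lowest point and double its radius repeatedly. The doubling step has two new ingredients.

1. A stable ball that is almost disconnected has one almost empty side, with constants independent of its area (Proposition 4.1).
2. Near the boundary of the half-space, the Gaussian-weighted Hodge Laplacian on $1$-forms has a spectral gap (Proposition 5.2).

The second ingredient extends a cutoff function on the known sheet to a function on a much larger ball, with bounded integral and very small energy. The first then forces this function to be bounded below on almost all of a ball larger than the sheet. This controls the area and the tilt there.

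Combining stability with Bochner's formula goes back to Schoen–Yau [SY], and Proposition 4.1 can be seen as a local, quantitative form of the one-end theorem of Cao–Shen–Zhu [CSZ]. Related Poincaré inequalities were obtained by compactness in [BG, Wa]. The use of a Gaussian weight follows Bakry–Émery [BÉ]. Lemma 3.2 adapts Bellettini's iteration [Be].

## 2. Preliminaries

Constants $C$ depend only on $n$ unless stated otherwise. Put
$$\alpha=\frac1{4n},\qquad \chi=\frac n{n-1},\qquad w=\nu_{n+1},\qquad g=|\nabla h|=\sqrt{1-w^2}.$$
We use the standard formulas
$$\nabla^2x=A\nu,\quad \nabla w=-A\nabla h,\quad \Delta w=-|A|^2w,\quad |\nabla g|\le|A|,\quad \operatorname{Ric}=HA-A^2 .$$
Splitting off the trace of $A$ gives $|Ae|\le\sqrt{1-1/n}\,|A|+|H|$ for unit vectors $e$. Hence
$$|Ae|^2+|H||A|\le(1-3\alpha)|A|^2+CH^2. \tag{2.1}$$

### Admissible balls

Call $\mathcal B=\mathcal B_r(q)$ *admissible* if there are a compact set $S_0\subset\mathbb R^{n+1}\setminus x(M)$ with $\mathcal H^{n-4}(S_0)=0$ (empty if $n\le4$) and a number $\Theta<\infty$ such that:

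* **(A1)** $\overline{\mathcal B}\setminus x^{-1}(U)$ is compact for every open $U\supset S_0$;
* **(A2)** $\mu(\mathcal B\cap x^{-1}(B_s(\xi)))\le\Theta s^n$ for all $\xi\in S_0$ and $s>0$.

The number $\Theta$ serves only to justify approximation arguments and enters no estimate. Admissible balls have finite area, and balls contained in them are admissible. A ball with compact closure is admissible.

**Lemma 2.1.** *In setting (II), the varifold associated with $x$ has generalized mean curvature bounded by $|H|$ in all of $B_R$. Every ball $\mathcal B_r(q)$ with $|x(q)|+r<R$ is admissible.*

*Proof.* The first assertion is a removability statement of a classical type (compare [HL]). It is local, and trivial if $S=\emptyset$, so we may assume $n\ge5$ and $|H|R\le1$. For $\xi\in S$ and $\varrho=|x-\xi|$,
$$\Delta\varrho^{4-n}=-(n-4)\varrho^{2-n}\big(n+H(x-\xi)\cdot\nu-(n-2)|\nabla\varrho|^2\big)\le0 .$$

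Let $Y\in C_c^1(B_R;\mathbb R^{n+1})$, and take $\psi\in C_c^\infty(B_R)$ equal to $1$ on $\operatorname{spt}Y$. Cover $S\cap\operatorname{spt}\psi$ by finitely many balls $B_{r_i}(\xi_i)$ with $\xi_i\in S$ and $\sum r_i^{n-4}<1/j$. Put
$$F_j=\sum_i\big(r_i/|x-\xi_i|\big)^{n-4},\qquad\varphi_j=(1-F_j)_+ .$$
Then $\psi\varphi_j$ has compact support in $M$, while $\varphi_j\to1$ and $\nabla\varphi_j\to0$ pointwise. Testing $\Delta F_j\le0$ with $\psi^2\varphi_j$ gives $\int\psi^2|\nabla\varphi_j|^2\le4\int|\nabla\psi|^2$. Since the area is locally finite, it follows that $\int|\psi||\nabla\varphi_j|\to0$. The divergence theorem for $\varphi_jY^\top$ now gives $\int\operatorname{div}_MY=-\int H\nu\cdot Y$ in the limit.

For the second assertion take $S_0=S\cap\overline{B}_{|x(q)|+r}$. Properness gives (A1), and the monotonicity formula [Si, §17] gives (A2). ∎

Let $\mathcal B=\mathcal B_r(q)$ be admissible. A *cutoff* is a Lipschitz function $\eta:M\to[0,1]$ that vanishes outside $\mathcal B_s(q)$ for some $s<r$. We write $H^1_0(\mathcal B)$ for the $H^1$ closure of the smooth compactly supported functions, or vector fields, on $\mathcal B$.

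Cover $S_0$ by finitely many balls $B_{r_i}(\xi_i)$ with $\xi_i\in S_0$ and $\sum r_i^{n-4}<1/j$. Set
$$\zeta_j=\min_i\min\{1,(|x-\xi_i|/r_i-1)_+\},$$
with $\zeta_j=1$ if $S_0=\emptyset$. Then $\zeta_j\to1$ pointwise, and $\zeta_j\eta$ has compact support in $\mathcal B$ for every cutoff $\eta$. Summing over the balls shows that, for $F\ge0$,
$$\sup_{\xi\in S_0,\ s\le2}\ s^{2-n}\!\int_{\mathcal B\cap x^{-1}(B_s(\xi))}\!F<\infty\quad\Longrightarrow\quad\int_{\mathcal B}F|\nabla\zeta_j|^2\to0. \tag{2.2}$$
Taking $F=1$ shows that $\eta f\in H^1_0(\mathcal B)$ for every cutoff $\eta$ and every bounded $f\in H^1(\mathcal B)$.

### Small tilt gives a graph

**Lemma 2.2.** *Let $q\in M$, and assume one of the following.*

*(a) $\mathcal B_r(q)$ is admissible, $g\le\alpha$ on it, and $D=D_{9r/10}(x'(q))$.*

*(b) Setting (II) holds, $D\subset\mathbb R^n$ is an open ball containing $x'(q)$, $g\le\alpha$ on $\{x'\in D\}$, and $x(\{x'\in D\})$ has compact closure $K\subset B_R$. In this case put $S_0=S\cap K$.*

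*Then $x$ maps the component $G$ of $\{x'\in D\}$ containing $q$ diffeomorphically onto $\operatorname{graph}(u)\setminus S_0$, where $u\in C^\infty(D)$ and*
$$|Du|\le\tfrac17,\qquad\operatorname{div}\frac{Du}{\sqrt{1+|Du|^2}}=\pm H. \tag{2.3}$$
*In case (a), $\mathcal B_{9r/10}(q)\subset G\subset\mathcal B_r(q)$.*

*Proof.* The map $x'$ is a local diffeomorphism wherever $g<1$. Let $S_0'$ be the projection of $S_0$ to $\mathbb R^n$. Choose $q_1\in G$ very close to $q$ with $y_1=x'(q_1)\notin S_0'$. Let $Z$ be the set of $y\in D$ for which the segment $[y_1,y]$ meets $S_0'$. It is relatively closed, and $\mathcal H^{n-1}(Z)=0$ because it lies in the cone over $S_0'$ with vertex $y_1$.

For $y\in D\setminus Z$, lift $[y_1,y]$ to $M$ starting at $q_1$. Lifting increases length by a factor at most $(1-\alpha^2)^{-1/2}<1.01$, so in case (a) the lift stays in $\mathcal B_{0.95r}(q)$. By (A1) or properness, the lift stays in a compact set on which $g\le\alpha$. It therefore exists along the whole segment.

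This defines a smooth section $\sigma:D\setminus Z\to G$ of $x'$, and $u=h\circ\sigma$ satisfies (2.3) on the connected set $D\setminus Z$. Since $\mathcal H^{n-1}(Z)=0$, the set $Z$ can locally be cut off by functions whose gradients tend to $0$ in $L^1$. Hence $u$ extends to a Lipschitz weak solution on $D$, which is smooth by elliptic regularity.

Let $D^*=\{y\in D:(y,u(y))\notin S_0\}$. Given $y\in D^*$, take $y_j\in D\setminus Z$ with $y_j\to y$. A subsequence of $\sigma(y_j)$ converges in $M$, again by (A1) or properness. The local inverse of $x'$ at the limit point is defined on a ball $D'\ni y$ and agrees with $\sigma$ at some $y_j$. It therefore agrees with $\sigma$ on the connected set $D'\setminus Z$. Thus $\sigma$ extends smoothly to $D^*$.

The image $\sigma(D^*)$ is open and connected. It is closed in $\{x'\in D\}$ because $x(M)\cap S_0=\emptyset$. So it equals $G$. In case (a), the inclusion $\mathcal B_{9r/10}(q)\subset G$ follows from connectedness, and $G\subset\mathcal B_r(q)$ follows from the length bound. ∎

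Suppose that $u$ satisfies (2.3) on $D_r$, with $u(0)=0$, $u\ge-tr$ and $|H|\le t/r$ for some $t\le1$. Harnack's inequality and interior estimates [GT, Theorems 8.17, 8.18, 13.1 and 6.2] give
$$r^{-1}|u|+|Du|+r|D^2u|\le Ct\quad\text{on }D_{3r/4}. \tag{2.4}$$

### Removing the volume constraint

Call a ball $\mathcal B$ *$\kappa$-stable* if it is admissible, $H^2\le\kappa$, and
$$\int|A|^2\varphi^2\le\int|\nabla\varphi|^2+\kappa\int\varphi^2\qquad\text{for all }\varphi\in H^1_0(\mathcal B). \tag{2.5}$$
By Fatou's lemma it suffices to check this on $C_c^\infty(\mathcal B)$. Dilation by the factor $1/s$ replaces $\kappa$ by $s^2\kappa$.

**Lemma 2.3.** *If $x$ is weakly stable, $\mathcal B_{5r}(q)$ is admissible, and $|H|r\le1/5$, then $\mathcal B_r(q)$ is $144r^{-2}$-stable.*

*Proof.* Take $r=1$ and $x(q)=0$. Write $d=d(q,\cdot)$ and $V(s)=\mu(\mathcal B_s(q))$. On $\mathcal B_5(q)$ we have $|x|\le d$ and $\operatorname{div}x^\top=n+Hx\cdot\nu\ge1$. Integrating against the cutoff $(1/\max\{d,2\}-1/3)_+$ gives
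$$\frac{V(2)}6+\int_{\{2\le d<3\}}\Big(\frac1d-\frac13\Big)\le\int_{\{2\le d<3\}}\frac1d .$$
Thus $V(2)\le\frac23V(3)$.

Put $t_k=4-2^{-k}$ and $a_k=V(t_k)/V(1)\ge1$ for $k\ge0$. There is a $k$ with $a_{k+1}\le4^{1-k}a_k^2$. Otherwise induction would give $a_k\ge4^k$ for all $k$, contradicting $V(4)<\infty$.

For this $k$, let $\psi$ be the piecewise linear function of $d$ that vanishes for $d\le1$ and for $d\ge t_{k+1}$, and equals $1$ for $2\le d\le t_k$. Then
$$\int\psi\ge\frac{V(t_k)}3,\qquad\int|\nabla\psi|^2\le4^{k+1}V(t_{k+1})\le\frac{16V(t_k)^2}{V(1)} .$$

Given $\varphi\in C_c^\infty(\mathcal B_1(q))$, put $b=\int\varphi/\int\psi$. By Cauchy–Schwarz, $b^2\le9V(1)V(t_k)^{-2}\int\varphi^2$. Weak stability extends by approximation to mean-zero functions in $H^1_0(\mathcal B_5(q))$, so it applies to $\varphi-b\psi$. Since $\varphi$ and $\psi$ have disjoint supports,
$$\int|A|^2\varphi^2\le\int|\nabla\varphi|^2+b^2\int|\nabla\psi|^2\le\int|\nabla\varphi|^2+144\int\varphi^2 .\qquad∎$$

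## 3. Analysis on a 1-stable ball

We identify vector fields with $1$-forms. For a smooth positive weight $\gamma$, put $\operatorname{div}_\gamma X=\gamma^{-1}\operatorname{div}(\gamma X)$. For compactly supported $X$, the integrated Bochner formula is
$$\int\big(|dX|^2+(\operatorname{div}_\gamma X)^2\big)\gamma=\int\big(|\nabla X|^2+(\operatorname{Ric}-\nabla^2\log\gamma)(X,X)\big)\gamma. \tag{3.1}$$
We use only $\gamma=1$ and $\gamma=e^{-|x|^2/2}$. For these weights, (3.1) extends to $X\in H^1_0(\mathcal B)$ on a $1$-stable ball, because (2.5) gives $\int|A|^2|X|^2\le\|X\|_{H^1}^2$.

**Lemma 3.1.** *Let $\mathcal B$ be $\kappa$-stable with $\kappa\le1$. For functions $\varphi$ and vector fields $X$ in $H^1_0(\mathcal B)$, and for $0<k\le\alpha$,*
$$\Big(\int|\varphi|^{2\chi}\Big)^{1/\chi}\le C\int\big(|\nabla\varphi|^2+\varphi^2\big), \tag{3.2}$$
$$\int|\nabla X|^2\le C\int\big(|dX|^2+(\operatorname{div}X)^2+|X|^2\big), \tag{3.3}$$
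$$\int_{\{g>k\}}\Big(1-\frac kg\Big)|A|^2\varphi^2\le C\int_{\{g>k\}}\big(g^2|\nabla\varphi|^2+\kappa\varphi^2\big), \tag{3.4}$$
$$\int|A|^2\varphi^2\le C\int\big(g^2|\nabla\varphi|^2+\kappa\varphi^2\big). \tag{3.5}$$

For stable minimal hypersurfaces, (3.5) is Schoen's inequality (see [SS]) and (3.4) is due to Bellettini [Be].

*Proof.* We may take $\varphi$ and $X$ smooth and compactly supported. Inequality (3.2) is the Michael–Simon inequality [MS], namely $\|f\|_{L^\chi}\le C\int(|\nabla f|+|Hf|)$, applied to $f=\varphi^2$.

By (2.1), $\operatorname{Ric}\ge-(1-3\alpha)|A|^2-C\kappa$. Insert this in (3.1) with $\gamma=1$ and apply (2.5) to $|X|$. The term $3\alpha\int|\nabla X|^2$ remains, and (3.3) follows.

Where $g>0$, put $e=\nabla h/g$. From $g^2=1-w^2$ and (2.1),
$$g\Delta g+|A|^2g^2=|A|^2-\frac{|\nabla w|^2}{g^2}=|A|^2-|Ae|^2\ge3\alpha|A|^2-C\kappa .$$
Let $f=(g-k)_+$. Since $k\le\alpha\le\alpha/g$, on $\{g>k\}$ we have
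$$\Delta g+|A|^2f\ge\frac{2\alpha|A|^2-C\kappa}{g}.$$
Applying (2.5) to $f\varphi$ and integrating by parts gives
$$\int_{\{g>k\}}f(\Delta g+|A|^2f)\varphi^2\le\int f^2\big(|\nabla\varphi|^2+\kappa\varphi^2\big).$$
This proves (3.4). Finally, $A=0$ almost everywhere on $\{g=0\}$, because $\nu=\pm e_{n+1}$ there. So (3.5) follows by letting $k\downarrow0$. ∎

We will use twice the following fact, which is immediate by induction. If $K>1$ and $e_j\ge0$, then
$$e_{j+1}\le C(K^je_j)^\chi\ \text{ for all }j,\quad e_0\le(CK^n)^{1-n}\qquad\Longrightarrow\qquad e_j\le K^{-nj}e_0 . \tag{3.6}$$

**Lemma 3.2.** *There is $\varepsilon_1(n)>0$ with the following property. If $\mathcal B_{r+1}(q)$ is $1$-stable and $\mu(\mathcal B_{r+1}(q)\cap\{g>\alpha/2\})\le\varepsilon_1$, then $g\le\alpha$ on $\mathcal B_r(q)$.*

*Proof.* Put
$$\Omega_j=\mathcal B_{r+2^{-j}}(q),\qquad k_j=\alpha(1-2^{-j-1}),\qquad m_j=\mu(\Omega_j\cap\{g>k_j\}).$$
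Let $\eta$ be a cutoff for $\Omega_j$, equal to $1$ on $\Omega_{j+1}$, with $|\nabla\eta|\le2^{j+2}$. Let $k'=(k_j+k_{j+1})/2$. On $\{g>k'\}$ we have $1-k_j/g\ge\alpha2^{-j-3}$. So (3.4) with $k=k_j$ gives
$$\int_{\{g>k'\}}|A|^2\eta^2\le C8^jm_j .$$
Apply (3.2) to $(g-k')_+\eta$ and use $|\nabla g|\le|A|$. We obtain $4^{-j}m_{j+1}^{1/\chi}\le C8^jm_j$. If $m_0$ is small, (3.6) gives $m_j\to0$, which proves the lemma. ∎

**Lemma 3.3 (resolvent).** *Let $\mathcal B$ be $1$-stable, let $\gamma$ be $1$ or $e^{-|x|^2/2}$, and let $\|\cdot\|$ be the norm of $L^2(\mathcal B,\gamma\mu)$. Given $\lambda>0$ and a bounded $f\in H^1(\mathcal B)$, let $v$ minimize $\|\nabla v\|^2+\lambda\|f-v\|^2$ over $H^1(\mathcal B)$, and put $z=f-v$. Then $\inf f\le v\le\sup f$, $\int_{\mathcal B} v\gamma=\int_{\mathcal B} f\gamma$, and*
$$\int_{\mathcal B}\nabla v\cdot\nabla\varphi\,\gamma=\lambda\int_{\mathcal B} z\varphi\,\gamma\qquad\text{for all }\varphi\in H^1(\mathcal B), \tag{3.7}$$
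$$\|\nabla v\|^2+\|\nabla z\|^2+2\lambda\|z\|^2=\|\nabla f\|^2. \tag{3.8}$$
*For each cutoff $\eta$, the field $X=\eta\nabla v$ belongs to $H^1_0(\mathcal B)$ and satisfies*
$$|dX|\le|\nabla\eta||\nabla v|,\qquad|\operatorname{div}_\gamma X|\le|\nabla\eta||\nabla v|+\lambda\eta|z|. \tag{3.9}$$

*Proof.* The minimizer exists and is unique, and truncation gives its bounds. Equation (3.7) is the Euler–Lagrange equation. The choices $\varphi=1$ and $\varphi=z$ give the equality of integrals and (3.8). By elliptic regularity $v\in H^2_{\rm loc}$, and $\operatorname{div}_\gamma\nabla v=-\lambda z$. This gives (3.9).

To cross $S_0$ we argue as in [BCW, Appendix A]. Let $\xi\in S_0$ and $s\le2$. Let $\psi$ be a standard ambient bump function, equal to $1$ on $B_s(\xi)$ and supported in $B_{2s}(\xi)$. Test (3.7) with $\psi^2v$. Since $v$ and $z$ are bounded, (A2) gives
$$\int_{\mathcal B\cap x^{-1}(B_s(\xi))}|\nabla v|^2\le C's^{n-2},$$
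with $C'$ independent of $\xi$ and $s$. By (2.2), the compactly supported fields $\zeta_jX$ converge to $X$ in $L^2$, together with their exterior derivatives and divergences. By (3.3) they are Cauchy in $H^1$. ∎

## 4. Quantitative connectedness

For $f\in H^1(\Omega)$ with values in $[0,1]$, define
$$\mathcal E(f;\Omega)=\int_\Omega|\nabla f|^2+\mu(\Omega\cap\{0<f<1\}).$$

**Proposition 4.1.** *There is $\varepsilon_2(n)>0$ with the following property. Let $\mathcal B_{r+1}(q)$ be $1$-stable, and suppose that $e_0=\mathcal E(f;\mathcal B_{r+1}(q))\le\varepsilon_2$. Then, for some $\iota\in\{0,1\}$,*
$$\int_{\mathcal B_r(q)}|f-\iota|^2\le Ce_0 .$$

*Proof.* Put $\Omega_j=\mathcal B_{r+2^{-j}}(q)$, $f_0=f$, and $T(t)=\min\{1,(3t-1)_+\}$. Suppose that $f_j:\Omega_j\to[0,1]$ has been defined, and write $e_j=\mathcal E(f_j;\Omega_j)$. Apply Lemma 3.3 to $f_j$ on $\Omega_j$, with $\gamma=1$ and $\lambda=1$, to obtain $v$. Define $f_{j+1}=T(v)$ on $\Omega_{j+1}$.

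By (3.8),
$$\int_{\Omega_j}\big(|\nabla v|^2+|v-f_j|^2\big)\le e_j .$$
The function $\min\{f_j,1-f_j\}$ vanishes outside a set of measure at most $e_j$. Hence $\int_{\Omega_j}\min\{v,1-v\}^2\le Ce_j$.

Take $\eta$ as in the proof of Lemma 3.2, and set
$$F=\eta\big(|\nabla v|+\min\{v,1-v\}\big).$$
Lemma 3.3 and (3.3) show that $F\in H^1_0(\Omega_j)$ and $\|F\|_{H^1}^2\le C4^je_j$.

On $\Sigma=\Omega_{j+1}\cap\{1/3<v<2/3\}$ we have $F\ge|\nabla v|+1/3$. Therefore, by (3.2),
$$e_{j+1}=\int_\Sigma\big(9|\nabla v|^2+1\big)\le C\int F^{2\chi}\le C(4^je_j)^\chi .$$
If $\varepsilon_2$ is small, (3.6) gives $e_j\le4^{-nj}e_0$.

Since $T$ is $3$-Lipschitz and fixes $0$ and $1$,
$$\|f_{j+1}-f_j\|_{L^2(\Omega_{j+1})}\le3\|v-f_j\|_{L^2(\Omega_j)}+\|T(f_j)-f_j\|_{L^2(\Omega_j)}\le4\sqrt{e_j}.$$
So $f_j$ converges in $L^2(\mathcal B_r(q))$ to a function at distance at most $C\sqrt{e_0}$ from $f$. Because $e_j\to0$, the limit has zero gradient and takes only the values $0$ and $1$. The ball is connected, so the limit is constant. ∎

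## 5. A spectral gap near the boundary of a half-space

In this section we fix $\rho\ge1$, put $P=\rho+3$, and assume that
$$\Omega=\mathcal B_P(q)\text{ is }\varepsilon^2\text{-stable},\qquad x(q)=0,\qquad h\ge-\varepsilon\text{ on }\Omega, \tag{5.1}$$
where $0<\varepsilon\le1/P$. We take $\gamma=e^{-|x|^2/2}$ and write $\|\cdot\|$ for the norm of $L^2(\Omega,\gamma\mu)$.

The symbol $o(1)$ denotes a quantity bounded by a function of $(n,P,\varepsilon)$ that tends to $0$ as $\varepsilon\to0$. In particular it is uniform in the immersion. Since $e^{-P^2/2}\le\gamma\le1$ on $\Omega$, weighted and unweighted norms are interchangeable in $o(1)$ terms.

On $\Omega$, consider
$$\ell=h+2\varepsilon+\varepsilon(P^2-|x|^2)\ge\varepsilon .$$
It satisfies $\Delta\ell=Hw-2\varepsilon(n+Hx\cdot\nu)\le0$. Testing this with $\varphi^2/\ell$ gives the Hardy inequality
$$\int|\nabla\log\ell|^2\varphi^2\le4\int|\nabla\varphi|^2\qquad\text{for }\varphi\in H^1_0(\Omega).$$

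Define $\beta,\tilde\beta:\Omega\to[0,1]$ by the following conditions, interpolating linearly in $\log\ell$:

* $\beta=1$ where $\ell\le\varepsilon^{3/4}$, and $\beta=0$ where $\ell\ge\varepsilon^{1/2}$;
* $\tilde\beta=1$ where $\ell\le\varepsilon^{1/2}$, and $\tilde\beta=0$ where $\ell\ge\varepsilon^{1/4}$.

Both functions are Lipschitz, with gradients bounded by $4|\nabla\log\ell|/|\log\varepsilon|$. On $\{\ell\le\varepsilon^{1/4}\}$ we have
$$g\le\varepsilon^{1/4}|\nabla\log\ell|+2\varepsilon P,\qquad|x\cdot\nu|\le Pg+|h|\le Pg+\varepsilon^{1/4}.$$
Put
$$\omega=|\nabla\beta|^2+|\nabla\tilde\beta|^2+\big(g^2+(x\cdot\nu)^2\big)\mathbf 1_{\{\ell\le\varepsilon^{1/4}\}} .$$
The Hardy inequality then gives
$$\int\omega\varphi^2\le o(1)\|\varphi\|_{H^1}^2\qquad\text{for all }\varphi\in H^1_0(\Omega). \tag{5.2}$$

Let $W=\mathcal B_\rho(q)\cap\{\ell\le\varepsilon^{1/2}\}$. The next lemma says that on $W$ the weight $\gamma$ can be inserted in the stability inequality at almost no cost.

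**Lemma 5.1.** *If $\varphi\in H^1_0(\Omega)$ vanishes almost everywhere outside $W$, then*
$$\|\varphi A\|^2\le(1+\alpha)\|\nabla\varphi\|^2+o(1)\|\varphi\|_{H^1}^2 .$$

*Proof.* By truncation we may assume that $\varphi$ is bounded. Choose $1$-Lipschitz cutoffs $\eta$ and $\tilde\eta$ such that $\eta=1$ on $\mathcal B_\rho(q)$, $\eta=0$ outside $\mathcal B_{\rho+1}(q)$, and $\tilde\eta=1$ on $\mathcal B_{\rho+1}(q)$.

Write $\varphi=v+z$ as in Lemma 3.3, with $\lambda=\lambda(n,P)$ chosen below. Since $\varphi=\tilde\beta\eta\varphi$,
$$\|\varphi A\|\le\|\eta zA\|+\|\tilde\beta\eta vA\| . \tag{5.3}$$

For the first term, apply (2.5) to $\eta z\sqrt\gamma$. Since $|\nabla\log\gamma|\le P$, this gives
$$\|\eta zA\|^2\le(1+\alpha)\big(\|\nabla z\|^2+C_1\|z\|^2\big),\qquad C_1=C_1(n,P).$$
Choose $\lambda=C_1$. By (3.8), the right side is at most $(1+\alpha)\|\nabla\varphi\|^2$.

For the second term, (3.8), (3.9) and (3.3) give
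$$\|v\|_{H^1}+\|\eta\nabla v\|_{H^1}\le C(n,P)\|\varphi\|_{H^1}.$$
Apply (3.5) to $\tilde\beta\eta v$, and then apply (5.2) to $|\eta\nabla v|$ and to $\tilde\eta v$. We obtain
$$\|\tilde\beta\eta vA\|^2\le C\int\omega\big(|\eta\nabla v|^2+(\tilde\eta v)^2\big)+C\varepsilon^2\int_\Omega v^2\le o(1)\|\varphi\|_{H^1}^2 .$$
Squaring (5.3) finishes the proof. ∎

**Proposition 5.2.** *Suppose that $\varepsilon$ is small, depending only on $n$ and $P$. Then every vector field $X\in H^1_0(\Omega)$ that vanishes almost everywhere outside $W$ satisfies*
$$\|X\|\le2\big(\|dX\|+\|\operatorname{div}_\gamma X\|\big).$$

*Proof.* We have $-\nabla^2\log\gamma=\mathrm{Id}+(x\cdot\nu)A$. By (2.1) and Young's inequality,
$$\operatorname{Ric}-\nabla^2\log\gamma\ge1-(1-2\alpha)|A|^2-C(x\cdot\nu)^2-C\varepsilon^2 .$$
Insert this in (3.1), and apply Lemma 5.1 and (5.2) to $|X|$. Since $(1-2\alpha)(1+\alpha)\le1-\alpha$,
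$$\|dX\|^2+\|\operatorname{div}_\gamma X\|^2\ge\alpha\|\nabla X\|^2+\|X\|^2-o(1)\|X\|_{H^1}^2\ge\tfrac14\|X\|^2 .\qquad∎$$

## 6. Doubling the radius of a sheet

**Proposition 6.1.** *There are $L\ge6$, $P>2L$ and $\varepsilon\in(0,1)$, depending only on $n$, with the following property. If (5.1) holds and $g\le\alpha$ on $\mathcal B_L(q)$, then $g\le\alpha$ on $\mathcal B_{2L}(q)$.*

*Proof.* We choose $L$ large, then $\lambda\in(0,1)$ small, and finally $\varepsilon$ small. We set $\rho=\lambda^{-2}$ and $P=\rho+3$, and we require $\rho\ge4L+4$. We use the notation of Section 5. In Steps 1 and 2, the constants $C$ are independent of $L$, $\lambda$ and $\varepsilon$.

**Step 1: a function on the known sheet.** Lemma 2.2 gives a graphical component $G\subset\mathcal B_L(q)$ over $D_{9L/10}$. Define
$$f=\min\{1,(L/3-|x'|)_+\}\ \text{ on }G,\qquad f=0\ \text{ elsewhere}.$$
This function is Lipschitz on $M$. Since $G$ is a single graph with slope at most $1/7$,
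$$\int f\gamma\le C,\qquad\|\nabla f\|^2\le E_L:=2\int_{\mathbb R^n\setminus D_{L/3-1}}e^{-|y|^2/2}\,dy .$$
Note that $E_L\to0$ as $L\to\infty$. We assume $E_L\le1$.

Let $G_1=G\cap\{|x'|<1\}$. Then $\mu(G_1)\ge|D_1|$, and on $G_1$ we have $f=1$ and $\gamma\ge e^{-1}$. By (2.4), $|h|\le CL^2\varepsilon$ on $G_1$. Hence $\beta=1$ on $G_1$ when $\varepsilon$ is small.

**Step 2: making the energy small.** Apply Lemma 3.3 to $f$ on $\Omega$, with the Gaussian weight and the parameter $\lambda$. Then $0\le v\le1$ and $\int_\Omega v\gamma\le C$. Together with (3.8), this gives
$$\|v\|+\|z\|\le C,\qquad\|\nabla v\|^2+\|\nabla z\|^2\le E_L\le1 .$$

Let $\eta$ be a cutoff equal to $1$ on $\mathcal B_{\rho/2}(q)$ and to $0$ outside $\mathcal B_\rho(q)$, with $|\nabla\eta|\le2\lambda^2$. By (3.9) and (3.3), the $H^1$ norms of $\eta v$ and $\eta\nabla v$ are bounded in terms of $n$ and $\lambda$. So (5.2) gives
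$$\int\omega\eta^2\big(v^2+|\nabla v|^2\big)=o(1). \tag{6.1}$$
Put $\theta=\beta\eta$, a cutoff that vanishes outside $W$. For small $\varepsilon$, (6.1) implies
$$\big\||\nabla\theta||\nabla v|\big\|+\|v\nabla\theta\|\le C\lambda^2 .$$

Apply Proposition 5.2 to $X=\theta\nabla v$. Using (3.9), we get
$$\|\theta\nabla v\|\le2\lambda\|\theta z\|+C\lambda^2\le C\lambda .$$
Next, test (3.7) with $\theta^2z$:
$$\lambda\|\theta z\|^2\le\|\theta\nabla v\|\,\|\nabla z\|+2\|\theta z\|\,\big\||\nabla\theta||\nabla v|\big\|\le C\lambda\sqrt{E_L}+C\lambda^2 .$$
Thus $\|\theta z\|^2\le C(\sqrt{E_L}+\lambda)$.

Set $F=\theta v$. On $G_1$ we have $1-F=\theta z$. By Chebyshev's inequality, we can now fix $L=L(n)$ so large that, for all small $\lambda$ and correspondingly small $\varepsilon$,
$$\mu(G_1\cap\{F\ge\tfrac12\})\ge\tfrac12|D_1|,\qquad\int F\gamma\le C,\qquad\|\nabla F\|\le C\lambda. \tag{6.2}$$

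**Step 3: using connectedness.** Let $\Omega'=\mathcal B_{2L+2}(q)$. Since $L$ is fixed, $\gamma$ is bounded below on $\Omega'$ by a positive dimensional constant. So (6.2) gives
$$\int_{\Omega'}|\nabla F|^2\le C\lambda^2,\qquad\mu(\Omega'\cap\{F>\tfrac14\})\le C .$$

Divide $(\frac14,\frac12)$ into $N=\lceil\lambda^{-1/2}\rceil$ equal intervals. One of them, say $(t,t+\frac1{4N})$, has preimage under $F$ of measure at most $C/N$ in $\Omega'$. The function $U=\min\{1,4N(F-t)_+\}$ therefore satisfies
$$\mathcal E(U;\Omega')\le CN^2\lambda^2+C/N\le C\sqrt\lambda .$$

For small $\lambda$, Proposition 4.1 gives $\int_{\mathcal B_{2L+1}(q)}|U-\iota|^2\le C\sqrt\lambda$ with $\iota\in\{0,1\}$. We have $U=1$ on $\{F\ge\frac12\}$, so (6.2) forces $\iota=1$ when $\lambda$ is small. We also have $U=0$ on $\{F\le\frac14\}$. We can therefore fix $\lambda=\lambda(n)$ so that
$$\mu(\mathcal B_{2L+1}(q)\cap\{F\le\tfrac14\})\le C\sqrt\lambda\le\varepsilon_1/2 .$$

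**Step 4: the tilt.** On $\{F>\frac14\}$ we have $\eta v>\frac14$. We also have $\beta>0$ there, and hence $\omega\ge g^2$. By (6.1),
$$\mu(\{F>\tfrac14,\ g>\alpha/2\})\le C\int\omega\eta^2v^2=o(1).$$
Fix $\varepsilon=\varepsilon(n)$ so small that all earlier requirements hold and this measure is at most $\varepsilon_1/2$. Then $\mu(\mathcal B_{2L+1}(q)\cap\{g>\alpha/2\})\le\varepsilon_1$, and Lemma 3.2 gives $g\le\alpha$ on $\mathcal B_{2L}(q)$. ∎

## 7. Proof of Theorem A

Scale so that $R=1$. With $L,P,\varepsilon$ from Proposition 6.1, put
$$s_0=\min\Big\{\frac1{10P},\frac\varepsilon{120}\Big\},\qquad c=\frac{s_0}{10},\qquad\tau=\sqrt\delta .$$
All smallness conditions on $\delta$ below depend only on $n$.

Call $q$ *central* if $d(p,q)<1/4$ in case (I), or if $|x(q)|<1/4$ in case (II). For central $q$, the ball $\mathcal B_{1/2}(q)$ is admissible. By Lemma 2.3, $\mathcal B_{1/10}(q)$ is $120^2$-stable. After translation and scaling, Proposition 6.1 gives the following for central $q$ and $0<s\le s_0$:
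$$\left.\begin{array}{l}h\ge h(q)-\varepsilon s\ \text{ on }\mathcal B_{Ps}(q)\\ g\le\alpha\ \text{ on }\mathcal B_{Ls}(q)\end{array}\right\}\ \Longrightarrow\ g\le\alpha\ \text{ on }\mathcal B_{2Ls}(q). \tag{7.1}$$

**Claim.** *If $\delta$ is small, then $g\le\alpha$ on $\mathcal B_c(p)$, and $|h|\le C\delta$ on $\mathcal B_{c/2}(p)$.*

The second assertion follows from the first by Lemma 2.2 and (2.4). We prove the first.

*Case (I).* As in Ekeland's variational principle, let $q$ minimize $h+\tau d(p,\cdot)$ on the compact set $\{d(p,\cdot)\le1/2\}$. The minimum is at most $0$, so $d(p,q)\le\tau$. By the triangle inequality,
$$h\ge h(q)-\tau d(q,\cdot)\quad\text{on }\mathcal B_{1/4}(q).$$
In particular $g(q)\le\tau<\alpha$, so $g\le\alpha$ near $q$. If $\tau P\le\varepsilon$, the first hypothesis of (7.1) holds for every $s\le s_0$. Iterating (7.1) from a sufficiently small scale gives $g\le\alpha$ on $\mathcal B_{s_0}(q)$. This ball contains $\mathcal B_c(p)$ when $\tau\le c$.

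*Case (II).* Let $M'$ be the component of $x^{-1}(B_c)$ containing $p$. Let $\xi$ minimize $y\mapsto y_{n+1}+\tau|y|^2$ on $\overline{x(M')}$. The minimum is at most $0$, so $\xi_{n+1}\le0$ and $|\xi|\le\delta^{1/4}\le c/4$. On $M'$,
$$h\ge\xi_{n+1}-\tau(|x|^2-|\xi|^2)\ge\xi_{n+1}-\tau|x-\xi|. \tag{7.2}$$

The point $\xi$ may belong to $S$, so we first find a starting scale. The restriction of $x$ to $M'$ satisfies (II) in $B_c$. By Lemma 2.1 and [Si, §42], its varifold has a tangent cone $\mathbf C$ at $\xi$, which is a stationary integral cone. By (7.2), $\mathbf C$ lies in $\{y\cdot e\ge0\}$, where $e=e_{n+1}+2\tau\xi$.

Test stationarity with $\psi(|y|)e$, where $\psi$ is nonincreasing, compactly supported and constant near $0$. Since the position vector is tangent to the cone,
$$\int\psi'(|y|)\frac{y\cdot e}{|y|}\,d\|\mathbf C\|=0 .$$
Hence $\mathbf C$ is supported in $e^\perp$. For small $\delta$, this hyperplane has tilt less than $\alpha/2$. By varifold convergence, there is $t\in(0,c/100)$ with
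$$\mu\big(M'\cap\{|x-\xi|<3t,\ g>\alpha/2\}\big)\le\varepsilon_1t^n .$$
Choose $q\in M'$ with $|x(q)-\xi|\le\tau t/L$. Then $q$ is central and $\mathcal B_{2t}(q)\subset M'\cap\{|x-\xi|<3t\}$. Lemma 3.2, applied at scale $t$, gives $g\le\alpha$ on $\mathcal B_t(q)$.

Now let $t/L\le s\le s_0$, so that $|x(q)-\xi|\le\tau s$. There are two possibilities.

* If $Ps\le c/2$, then $\mathcal B_{Ps}(q)\subset M'$. On this ball, (7.2) gives $h\ge h(q)-\tau(P+2)s$.
* If $Ps>c/2$, we use $h(q)\le\tau s$. This gives $h\ge-\delta\ge h(q)-(\tau+2P\delta/c)s$ on all of $M$.

For small $\delta$, the first hypothesis of (7.1) therefore holds for all these $s$. Iterating from $s=t/L$ gives $g\le\alpha$ on $\mathcal B_{s_0}(q)$.

Apply Lemma 2.2(a) to this ball. The set $M'$ is connected, contains $q$, and projects into $D_c\subset D_{9c}(x'(q))$. Hence $M'\subset G\subset\mathcal B_{s_0}(q)$. Since $\mathcal B_c(p)\subset M'$, the Claim follows.

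**Conclusion of the proof.** Suppose that $p'\in\mathcal B_{3/4}(p)$ and $|h(p')|\le K\delta$. After translation and restriction, the hypotheses of the theorem hold at $p'$, with radius $1/4$ and with $4(K+1)\delta$ in place of $\delta$. If this number is small, the Claim gives $g\le\alpha$ and $|h|\le C(K+1)\delta$ on $\mathcal B_{c/8}(p')$.

Every point of $\mathcal B_{3/4}(p)$ can be reached from $p$, within that ball, by a number of steps of length less than $c/8$ that is bounded in terms of $n$. So if $\delta_0(n)$ is small enough, $g\le\alpha$ on $\mathcal B_{3/4}(p)$.

Lemma 2.2 now gives a graph over $D_{27/40}$, and (2.4) gives (1.1) on $D_{1/2}$. The part of the graph over $D_{1/2}$ remains connected after removing $S$, so it corresponds to the component in the statement. ∎

## 8. Proofs of the corollaries

**Proof of Corollary B.** Take $R=1$. Choose $\delta_*=\delta_*(n)\le\min\{\delta_0,1\}$ with $C\delta_*\le\alpha$, where $C$ is the constant in (1.1). Put
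$$r=\frac{\delta_*}{10(1+|H|)},$$
and require $\delta_1\le\delta_*^2/20$. If $|x(p)|<9/10$, then $|H|r\le\delta_*$ and $h\ge h(p)-2\delta\ge h(p)-\delta_*r$. Theorem A, applied in $B_r(x(p))$, gives $g(p)\le\alpha$.

Lemma 2.2(b) now applies to every component of $\{|x'|<3/4\}$. Each component has area at least $|D_{3/4}|$, so there are finitely many.

Let $u$ be the function corresponding to one component. Since $|u|\le\delta$, each of the functions $\pm u-16\delta|y|^2$ attains its maximum over $\overline D_{1/2}$ at an interior point. Evaluating (2.3) at these two points gives $|H|\le32n\delta$. For small $\delta_1$, applying (2.4) to $u-u(0)$ yields (1.1).

Finally, suppose that $U=u_i-u_j$ changes sign for two of the graphs. After interchanging $i$ and $j$ if necessary, (2.3) shows that $U$ is a subsolution of a linear elliptic equation with no zeroth-order term. Hopf's lemma, applied on a ball in $\{U<0\}$ that touches $\{U=0\}$, gives a point where $U=0$ and $DU\ne0$. The graphs then cross transversally along an $(n-1)$-dimensional set, which cannot be contained in $S$. So if there are no transverse self-intersections, the graphs are ordered. ∎

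**Proof of Corollary C.** Translate so that $x(p)=0$. This does not change the lower limit in the hypothesis. By completeness, (I) holds for every $R$. Theorem A applies with $\delta=\delta_0$ along a sequence $R_j\to\infty$. The component in its conclusion contains $\mathcal B_{R_j/2}(p)$, so $|A|\le C/R_j$ on that ball. Hence $A\equiv0$, and by completeness $x(M)$ is a hyperplane. ∎

**Remark.** For $n\le6$, the area bound can also be removed from the curvature estimate [BCW, Theorem 1]. For a weakly stable immersion in setting (I), one has $|A|(p)\le C(R^{-1}+|H|)$. Otherwise Lemma 2.3 and the usual point-picking argument would produce a complete, non-flat, two-sided stable minimal immersion, which [HLW] excludes. This is a routine consequence of the stable Bernstein theorem. The proofs above do not use that theorem.
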